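\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newenvironment{proof}{\par\noindent{\em Proof.}\ }{\hfill$\Box$\par\medskip}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{k^{O(1)}}

\begin{document}
\title{Entropy-driven nematic order for long hard rods\\ on the cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider rods of a single length $k$ on $\bbZ^3$, interacting only by
hard-core exclusion. For $k$ large and every fugacity between
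$Ck^{-2}\log k$ and $\exp(k^{1/10})$, we prove that there are exactly three
extremal periodic Gibbs states. Each has a preferred axis, is translation
invariant, and has exponentially decaying correlations. The range covers
every fixed density in $(0,1)$ and begins within a logarithmic factor of the
uniqueness regime. Hard rods on the cubic lattice therefore do undergo a
phase transition, which Heilmann and Lieb had doubted. In three dimensions the
aligned packings compete with infinitely many layered packings of the same
free energy. We show that they are selected by the entropy of rare clusters of
misaligned rods, as predicted by Vigneshwar, Dhar and Rajesh.
\end{abstract}

\section{Introduction and results}

Onsager's explanation of the nematic phase of liquid crystals~\cite{On49} uses
no attractive force. Long thin molecules which merely cannot overlap leave
each other much more room when they are parallel, and above some density this
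gain should outweigh the loss of orientational entropy. The outcome is a fluid
with a preferred axis and no positional order. The simplest lattice system on
which to test this idea is the monomer--$k$-mer model, and the case of
physical interest is the cubic lattice.

\medskip
For $k=2$ there is no transition, by a theorem of Heilmann and
Lieb~\cite{HL72}. In~\cite{HL79} they obtained orientational order by adding
an attraction between dimers; see \cite{JL18,He25,He26b} for nematic order in
these models. They also expressed doubt that hard rods on a cubic lattice
would have any transition without such an attraction.

With exclusion alone, most rigorous results are planar. Bricmont, Kuroda and
Lebowitz~\cite{BKL84} treated needles with two orientations. Ioffe, Velenik and
Zahradn\'ik~\cite{IVZ06} proved nematic order for polydisperse rods on
$\bbZ^2$, and singled out two problems: rods of a single length, and three
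dimensions. Disertori and Giuliani~\cite{DG13} solved the first one on $\bbZ^2$
at fugacities $k^{-2}\ll z\ll k^{-1}$, where the rods cover a small fraction of
the sites. He~\cite{He26a} made their result quantitative and extended it to
rectangles. In three dimensions, Disertori, Giuliani and Jauslin~\cite{DGJ20}
treated a dilute gas of continuum plates, and noted that their coarse graining
does not reach rods. For rods on $\bbZ^3$, simulations show a nematic phase
when $k\ge7$ \cite{GKAO17,VDR17}. To our knowledge no transition has been
proved for any $k$.

\medskip
The cubic lattice presents an obstacle which is absent in the plane. Partition
$\bbZ^3$ into lines, and fill each line independently with rods. All such
partitions give the same free energy. Besides the three partitions into
parallel lines, there are infinitely many layered ones, in which each plane of
a stack picks one of its two directions at will. A flipped layer thus pays only
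for its perimeter, and the usual Peierls condition fails. A ``layered-nematic''
phase was in fact seen in the simulations of Vigneshwar, Dhar and
Rajesh~\cite{VDR17}. They argued that it is a finite-size effect, because a
formal expansion in the fugacity of the rods which pierce the layers favours
parallel layers at second order. At fixed density this preference is
exponentially small in $k$. We shall prove that it nevertheless determines the
phase.

\bigskip
Here is the model. A \emph{line} is a subset of $\bbZ^3$ of the form
$x+\bbZ e_i$, with $i\in\{1,2,3\}$. A \emph{rod}, or $i$-rod, is a set of $k$
consecutive sites of such a line. A configuration is a family of disjoint rods.
A probability measure on configurations is a \emph{Gibbs state} at fugacity
$z>0$ if the following holds for every finite $V\subset\bbZ^3$: given the rods
not contained in $V$, each compatible family of $n$ rods contained in $V$ has
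probability proportional to $z^n$. Define $a\in(0,1)$, $m$ and $\rho$ by
\begin{equation}\label{eq:am}
z=\frac{a}{(1-a)^k},\qquad m=1+(k-1)a,\qquad \rho=\frac{ka}{m}.
\end{equation}
The number $\rho$ is the fraction of covered sites in the one-dimensional
system at fugacity $z$.

\begin{thm}\label{thm:main}
There are constants $c,C,k_0>0$ such that the following holds for $k\ge k_0$.
\begin{enumerate}
\item If $z\le 1/(3k^2)$, the Gibbs state is unique.
\item If
\begin{equation}\label{eq:range}
C\,\frac{\log k}{k^2}\le z\le \exp\bigl(k^{1/10}\bigr),
\end{equation}
there are three extremal, translation invariant Gibbs states
$\mu^1,\mu^2,\mu^3$ such that
\[
\bigl|\mu^i(0\text{ belongs to an $i$-rod})-\rho\bigr|
+\mu^i(0\text{ belongs to a rod of another direction})
\le e^{-c\,ak^2/m^9}\le k^{-10}.
\]
Moreover there are $c',C'>0$, depending on $k$ and $z$, such that
\[
|\mu^i(fg)-\mu^i(f)\mu^i(g)|\le
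C'|A|\,\|f\|_\infty\|g\|_\infty\,e^{-c'\,\mathrm{dist}(A,B)}
\]
whenever $f$ depends only on the rods meeting a finite set $A$, and $g$ only on
those meeting a set $B$.
\end{enumerate}
\end{thm}

The first statement is standard, and is included for contrast. The second one
gives nematic states. The next theorem says that they have no competitors. In
particular there is no layered, columnar or crystalline phase in this range.

\begin{thm}\label{thm:all}
Under the assumptions of Theorem~\ref{thm:main}(2), every periodic Gibbs state
is a convex combination of $\mu^1,\mu^2,\mu^3$.
\end{thm}

\begin{rem}\rm
As $z$ runs through \eqref{eq:range}, $\rho$ increases from $O(k^{-1}\log k)$
to $1-O(k^{-1/10})$. So every fixed fugacity, and every fixed density in
$(0,1)$, is nematic for large $k$. The range is not expected to be optimal: the
logarithm should be unnecessary, and the nematic phase should persist much
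closer to full packing~\cite{VDR17}. We prove nothing about the order of the
transition or about the phase at the highest densities.
\end{rem}

Section~\ref{sec:lines} treats rods confined to disjoint lines. In
Section~\ref{sec:boxes} we bound the cost of departing from a partition into
lines, uniformly in the partition and with an almost sharp constant. This is
the main new estimate. In Section~\ref{sec:pert} we sum over small defects and
show that they penalize every change of direction between layers. This restores
a Peierls condition, on the scale $k^k$. The theorems are proved in
Section~\ref{sec:proofs}.

Several ingredients come from earlier work. The expansion around
one-dimensional partition functions is the strategy of~\cite{IVZ06}, and the
selection mechanism is the one proposed in~\cite{VDR17}. Lifting a degeneracy
by cheap excitations before applying Pirogov--Sinai theory is due to Bricmont
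and Slawny~\cite{BS89}. The seals of Section~\ref{sec:boxes} are a form of the
splitting of Markov chains~\cite{Nu78}, and the schemes used there are in the
spirit of Sapozhenko's containers~\cite{Sa87}. Section~\ref{sec:proofs} uses
van den Berg's disagreement percolation~\cite{vdB93}, as Hadas and
Peled~\cite{HP} did for hard squares.

\section{An exactly solvable case: rods confined to disjoint lines}
\label{sec:lines}

\subsection{The setup}
Set
\[
\lambda=ak^2,\qquad G=1-\frac1m=\frac{(k-1)a}{m},\qquad \zeta=m^{-k}.
\]
From now on we assume only that $k\ge k_0$ and
\begin{equation}\label{eq:H}
\lambda\ge C_0\,m^9\log k ,
\end{equation}
where $C_0$ is a large absolute constant. This follows from \eqref{eq:range}.
Indeed, if $a\le1/k$, then $m\le2$ and $z\le4a$. If $a>1/k$, then $\lambda>k$,
while $z\ge e^{ka}/k$ gives $m\le3k^{1/10}$. Since $ka\le2m$, \eqref{eq:H}
implies $m\le k^{1/8}$.

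The letters $c,C$ denote positive absolute constants, and $\poly$ denotes a
quantity bounded by an absolute power of $k$. None of them depends on $C_0$.
Hence a factor $e^{-c\lambda/m^9}$ absorbs any factor $\poly$. So do
$e^{-ckG}$ and $\zeta^{c/m}$, because
$\log(1/\zeta)\ge kG\ge\lambda/(2m)$.

Orient the lines in the positive direction. The \emph{state} of a bond is $0$
if no rod contains both its endpoints. Otherwise it is the number of sites of
that rod which precede the bond. Give a site the weight $1-a$ if it is vacant,
$a$ if it is the first site of a rod, and $1$ otherwise. By \eqref{eq:am},
products of site weights define the Gibbs states at fugacity $z$.

Along a single line, the site weights are the transition probabilities of a
Markov chain on $\{0,\dots,k-1\}$. From $0$ it moves to $0$ with probability
$1-a$ and to $1$ with probability $a$. From $t\ne0$ it moves to $t+1$ modulo
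$k$. We call it \emph{the chain}. Its stationary law is $\pi(0)=1/m$ and
$\pi(t)=a/m$ for $t\neq0$.

\subsection{One-dimensional partition functions}
Let $g_n$ be the total weight of the configurations of an interval of $n$
sites. It is the probability that the chain, started at $0$, is at $0$ after
$n$ steps. We say that an interval is \emph{traversed} if a single rod covers
it.

\begin{lem}\label{lem:1d}
\begin{enumerate}
\item[(a)] $g_n=(1-a)^n$ for $n<k$, and $g_n\le1-G/2$ for $n\ge k/2$.
\item[(b)] Let $2\le s\le G/(4a)$. Start the chain at $0$, and consider an
interval of $s$ sites separated from the starting bond by at least $s$ sites.
It is traversed with probability at least $as/2$. The same holds for any
initial state if the separation is at least $k+s$.
\item[(c)] Let $L\ge k^9$ and $\delta=e^{-k^2}$. Let $P^*(t,t')$ be the
probability that the chain goes from $t$ to $t'$ in $L$ steps, along a path
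which is not identically $0$. Then $P^*(t,t')\ge(1-\delta)\pi(t')$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first claim is clear. Put $q=(1-a)^{k-1}\le1/m$. For $k/2\le n<k$ we
have $g_n\le\sqrt q\le(1+q)/2\le1-G/2$. For $n=k-1+j$ with $1\le j\le k$, we
have $g_n=q(1-a)^j+p$, where $p=ja(1-a)^{j-1}\le1/2$. Hence
$g_n\le q(1-p)+p\le(1+q)/2$. For $n\ge2k$, use
$g_n=(1-a)g_{n-1}+ag_{n-k}$ and induction.

(b) Let the interval be $\{n+1,\dots,n+s\}$, with $n\ge s$. A rod starts at
$u+1$ with probability $ag_u\le a$. If $n\le k-s$, any rod with $u<s$ traverses
the interval, and $a\sum_{u<s}(1-a)^u\ge as/2$. If $n>k-s$, then by (a) some
rod contains both $n+1$ and $n+2$ with probability at least $G/2$. At most $s$
positions of this rod fail to traverse the interval, and $G/2-as\ge as$. For a
general initial state, wait for the first visit to $0$, which takes fewer than
$k$ steps.

(c) Let $k^3/2\le n\le k^3$, and put $j=\lfloor an/m\rfloor\ge m^2$ and
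$N=n-(k-1)j$. Then $0\le aN-j<m$. Keep only the configurations with $j$ rods,
and apply the standard lower bound on binomial probabilities:
\[
g_n\ge\binom Nj a^j(1-a)^{N-j}\ge
\frac1{N+1}\exp\Bigl(-\frac{(aN-j)^2}{Na(1-a)}\Bigr)\ge ck^{-3}.
\]
So, from any state, the chain is at $0$ after $k^3$ steps with probability at
least $ck^{-3}$. By Doeblin's argument its law after $L$ steps is within
$e^{-ck^3}$ of $\pi$. The zero path has probability at most $e^{-k^7}$, and
$\min\pi\ge k^{-3}$.
\end{proof}

\subsection{Line partitions}
A \emph{line partition} of $\bbZ^3$, or of a rectangular region, is a partition
of it into complete lines of the region. The \emph{pure} partition $\sigma_i$
consists of all lines of direction $i$.

\begin{lem}\label{lem:layer}
A line partition uses at most two directions, and each plane spanned by these
two contains lines of only one of them. In particular, a line partition of a
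rectangular region extends to $\bbZ^3$.
\end{lem}

\begin{proof}
Suppose that it contains the three lines $\{x_2=\alpha,\,x_3=\alpha'\}$,
$\{x_3=\beta,\,x_1=\beta'\}$ and $\{x_1=\gamma,\,x_2=\gamma'\}$. Each line
through the site $(\beta',\gamma',\alpha')$ crosses one of them, so this site
cannot be covered. The rest is immediate.
\end{proof}

A rod is \emph{misaligned} with respect to a line partition $\sigma$ if it is
not contained in a line of $\sigma$. It then crosses exactly $k$ lines of
$\sigma$. Let $F$ be a finite family of disjoint misaligned rods. In a large
cube, start each line of $\sigma$ from $\pi$, and leave its other end free. The
total weight of the configurations whose set of misaligned rods is $F$ equals
\begin{equation}\label{eq:wF}
w(F;\sigma)=a^{|F|}\prod_{\ell\in\sigma:\ \ell\text{ meets }F}
\Bigl(\frac1m\prod_j g_{n_j(\ell)}\Bigr),
\end{equation}
where the $n_j(\ell)\ge0$ are the lengths of the gaps between consecutive sites
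of $\ell$ covered by $F$. A single misaligned rod has weight $a\zeta$, whatever
$\sigma$ is. The dependence on $\sigma$ starts with pairs of rods.

\section{The cost of irregular boxes}\label{sec:boxes}

\subsection{Seals and regular boxes}
Fix
\begin{equation}\label{eq:param}
\vartheta=\frac1{300m},\qquad
s=\Bigl\lfloor\frac{\vartheta G}{48a}\Bigr\rfloor,\qquad
\eps=\vartheta\Bigl(\frac s{36k}\Bigr)^2,\qquad
\beta=a\eps s^2,\qquad L=sk^9 .
\end{equation}
Up to absolute constants, $s$ is $k/m^2$, $\eps$ is $m^{-5}$, and $\beta$ is
$\lambda/m^9$. We pave $\bbZ^3$ by \emph{boxes} of side $L$, and each box by
\emph{cells} of side $s$. Distances between boxes are sup-distances, measured
in boxes. Two boxes are neighbours if they are at distance $1$, and
connectedness refers to this relation. For a set of boxes, $|\cdot|$ is the
number of boxes.

Let $\ell$ be a line meeting a box $b$, and consider the states of the $L+1$
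bonds of $\ell$ which have an endpoint in $b$. We say that $\ell$ is
\emph{occupied} in $b$ if these states are not all $0$. Given the rods, we
\emph{seal} each occupied pair $(\ell,b)$ independently, with probability
$(1-\delta)\pi(t')/P^*(t,t')$, where $t$ and $t'$ are the first and last
states. This is a probability by Lemma~\ref{lem:1d}(c). If the states follow
the chain, then
\begin{equation}\label{eq:seal}
\bbP(\text{sealed, last state }t'\mid\text{first state }t)=(1-\delta)\pi(t').
\end{equation}

A box is \emph{good} if its occupied lines are all sealed and form a line
partition of it, called its \emph{pattern}. Otherwise it is \emph{bad}. Two
good boxes with a common face \emph{match} if every line through both belongs
to both patterns or to neither. A box is \emph{regular} if it and its $26$
neighbours are good, and any two of these boxes with a common face match. We
write $\mathcal D$ for the set of irregular boxes.

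Let $\Omega$ be a rectangular array of boxes and $\sigma$ a line partition of
$\bbZ^3$. We define a measure $\cW_{\Omega,\sigma}$ on configurations of bond
states and seals in $\Omega$.
\begin{itemize}
\item A bond entering or leaving $\Omega$ has state $0$, unless it lies on a
line of $\sigma$.
\item The boxes outside $\Omega$ are declared good, with the patterns induced
by $\sigma$. We keep only the configurations in which they are all regular.
\item The weight is the product of the site weights, of the probabilities of
the seals and non-seals, of a factor $\pi(t)$ for each bond entering $\Omega$
along $\sigma$ in state $t$, and of $(1-\delta)^{-L^2|\Omega|}$.
\end{itemize}

Every pattern has $L^2$ lines, and by \eqref{eq:seal} a good box forgets its
incoming states. Fix $\mathcal D$ and the patterns of the regular boxes. The
sum over the regular boxes then equals one, and leaves only a factor $\pi$ on
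each bond entering $\mathcal D$ along a pattern line. The remaining weight
factorizes over the connected components of $\mathcal D$, because regularity is
a conjunction of conditions on single boxes and on pairs with a common face.
For the same reason, the states of the bonds of pattern lines which join two
regular boxes are independent, with law $\pi$.

\begin{prop}\label{prop:cost}
There is an absolute constant $c_1\in(0,1/600]$ such that, with
$\eta=e^{-c_1\lambda/m^9}$, we have for all $\Omega$, $\sigma$ and $D$
\[
\cW_{\Omega,\sigma}(\mathcal D=D)\le\eta^{|D|}.
\]
If $R,R'$ are misaligned rods, possibly equal, which together cross $N$ lines
of $\sigma$, then
\[
\cW_{\Omega,\sigma}(\mathcal D=D;\ R\text{ and }R'\text{ are present})
\le\eta^{|D|}\,m^{-(1-\vartheta)N}.
\]
\end{prop}

These bounds include the sum over all patterns of the regular boxes, although a
single box has more than $2^L$ patterns. The rest of this section proves the
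proposition.

\subsection{Schemes}
A \emph{fibre} is the intersection of a line with a cell. A \emph{scheme} in a
cell is a triple $U=(U_1,U_2,U_3)$, where $U_i$ is a set of fibres of direction
$i$. We write $v(U)$ for the number of sites of the cell which $U$ does not
cover.

Identify the cell with $[s]^3$, where $[s]=\{1,\dots,s\}$, after an arbitrary
permutation of the axes. Given $A_1,A_2,A_3\subset[s]$, consider the
\emph{disjoint} scheme
\[
U_1=\{x_2\notin A_2,\ x_3\notin A_3\},\qquad
U_2=\{x_3\in A_3,\ x_1\notin A_1\},\qquad
U_3=\{x_2\in A_2,\ x_1\in A_1\}.
\]
It covers no site twice, and
\begin{equation}\label{eq:void}
v(U)=|A_1||A_3|(s-|A_2|)+|A_2|(s-|A_1|)(s-|A_3|).
\end{equation}
Consider also the \emph{crossed} scheme
\[
U_1=\{x_2\notin A_2,\ x_3\notin A_3\},\qquad U_2=\{x_3\in A_3\},\qquad
U_3=\{x_2\in A_2\}.
\]
It has $v(U)=0$, and covers $s|A_2||A_3|$ sites twice. A scheme is
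\emph{admissible} if it is of one of the following types:
\begin{enumerate}
\item[(I)] crossed, with $|A_2|,|A_3|\le\eps s$;
\item[(II)] disjoint, with all $|A_j|\le s/2$ and
$v(U)\ge\eps s^2(|A_1|+|A_2|)/8$;
\item[(III)] disjoint, with $v(U)\ge s^3/8$.
\end{enumerate}
By Lemma~\ref{lem:layer}, the line partitions of the cell are the schemes of
type (II) with $A_1=A_2=\emptyset$. For a triple $I$ of sets of fibres, put
\[
\mathrm{cost}(U,I)=\frac1s\sum_{i=1}^3|U_i\triangle I_i|+\frac{v(U)}{\eps s^2}.
\]

\begin{lem}\label{lem:scheme}
\begin{enumerate}
\item[(a)] For any configuration, some admissible scheme contains all the
traversed fibres of the cell.
\item[(b)] If $U$ is admissible, then $v(U)=0$ or $v(U)\ge\eps s^2/8$. If $U$
and $U'$ are admissible with $v(U)=v(U')=0$, and $U_i\ne U_i'$, then
$|U_i\triangle U'_i|\ge s/4$.
\item[(c)] For every $I$, we have
$\sum_{U\text{ admissible}}e^{-\beta\,\mathrm{cost}(U,I)/2}\le1+L^{-3}$.
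\end{enumerate}
\end{lem}

\begin{proof}
(a) A plane of the cell cannot contain traversed fibres of both its directions.
Award each plane to one of its two directions, respecting the traversed fibres.
The fibres whose two planes are both awarded to their own direction form a
disjoint scheme, and it contains every traversed fibre.

For each pair of directions, say that one beats the other if it receives at
least half of their common planes, breaking ties arbitrarily. If this relation
is cyclic, then the sites whose three planes all follow the majority are
uncovered, and the scheme is of type (III). Otherwise, number the directions so
that $1$ beats $2$ and $3$, and $2$ beats $3$. Then all $|A_j|\le s/2$, and
\eqref{eq:void} gives
\[
v\ge s|A_1||A_3|/2+s^2|A_2|/4 .
\]
If $|A_3|>\eps s$ or $|A_2|>\eps s$, the scheme is therefore of type (II). If
not, it is contained in the crossed scheme with the same $A_2,A_3$, which is of
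type (I).

(b) The first claim is read off the definitions. If $v(U)=0$, then $U$ is of
type (I) or a line partition. In both cases $U_i$ is a product $P\times Q$ in
which one factor is $[s]$, or both factors have at least $s/2$ elements. Let
$P'\times Q'$ be a different set of this kind. The claim is clear if one of the
two sets is empty. Otherwise we may assume, by symmetry, that there is
$p\in P\setminus P'$. Then $|Q'|\ge s/2$, and $\{p\}\times Q$ lies in the
symmetric difference. This suffices unless $|Q|<s/4$. In that case $P=[s]$, and
we use $\{p'\}\times(Q'\setminus Q)$ for some $p'\in P'$.

(c) By (b), at most one admissible scheme has cost less than $1/8$. We claim
that at most $k^{21t}$ have cost at most $t$, for every integer $t\ge1$. Type
(III) requires $t\ge s$, and there are at most $6\cdot8^s$ such schemes. For
type (II) we have $|A_1|+|A_2|\le8t$. Given $A_1$, the part of $U_2$ at height
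$x_3$ has two possible values, and they differ by at least $s/2$ fibres. Choosing
the one farther from $I_2$ costs at least $1/4$. So $A_3$ differs in at most
$4t$ elements from a set determined by $I$ and $A_1$. For type (I) the same
argument applies to both $A_2$ and $A_3$. This proves the claim. Since
$\beta\ge cC_0\log k$, (c) follows by summing over $t$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cost}}

\paragraph{Step 1: the field of schemes.}
To a configuration with $\mathcal D=D$ we attach a field $\cU=(U(Q))$, indexed
by all the cells $Q$ of $\bbZ^3$. In a good box, $U(Q)$ is the restriction of
the pattern. In a bad box it is given by Lemma~\ref{lem:scheme}(a), using a
fixed rule.

Let $I_i(Q)$ be the continuation into $Q$ of the fibres of direction $i$ in the
scheme of the preceding cell $Q-se_i$. Put
\[
\mathrm{cost}(Q)=\mathrm{cost}(U(Q),I(Q)),\qquad
\mathrm{cost}(\cU)=\sum_Q\mathrm{cost}(Q).
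\]
Outside $D$ we have $U(Q)=I(Q)$ and $\mathrm{cost}(Q)=0$. Choosing the schemes
in lexicographic order and using Lemma~\ref{lem:scheme}(c), we get
\begin{equation}\label{eq:entropy}
\sum_{\cU}e^{-\beta\,\mathrm{cost}(\cU)/2}\le(1+L^{-3})^{L^3|D|}\le e^{|D|}.
\end{equation}
We now fix $\cU$, which fixes the patterns outside $D$, and sum over the
regular boxes. This leaves the configuration in $D$ and a normalizing factor
$(1-\delta)^{-L^2|D|}\le2^{|D|}$.

\paragraph{Step 2: reduction to independent chains.}
A \emph{run} is a maximal union of consecutive fibres of $\cU$ along a line. It
is \emph{long} if it has at least $k-2s$ sites, and \emph{short} otherwise. We
use the following notation.
\begin{itemize}
\item $n_1$ is the number of long runs which have a last site. It is also the
number of those with a first site, since $\cU$ agrees with $\sigma$ far away.
\item $n_2$ is the number of short runs, and $S\ge sn_2$ is their total length.
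\item $v$ is the number of sites lying in no run.
\item $o$ is the number of sites lying in two runs, and $o'$ is the number
lying in two long runs.
\end{itemize}
A fibre contains at most $\eps s$ doubly covered sites. Therefore
\begin{equation}\label{eq:count}
o\le o'+S/2,\qquad \beta\,\mathrm{cost}(\cU)=2a\eps s(n_1+n_2)+av .
\end{equation}

Extend each long run by $s$ sites at each of its finite ends. A run can end
only in a bad box, or at a face between two irregular boxes, so the added sites
lie in $D$. The maximal intervals of an extended run which lie in $D$ are called
\emph{pieces}. Their total length is $L^3|D|-v+o-S+2sn_1$.

The fibres traversed by a rod all belong to one long run, and the rod lies in
the extension of that run. Thus a configuration in $D$ determines a path of the
chain on each piece, and is determined by these paths. Let $\bbP$ be the law of
independent chains on the pieces, with their seals. A chain starts from $\pi$
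if its piece begins at a bond entering $D$, and from $0$ otherwise.

If a site lies in $j\ge0$ pieces, the product of its weights in those pieces is
its true weight times $(1-a)^{j-1}$. So the weight of the configurations with
field $\cU$ is at most
\begin{equation}\label{eq:chains}
2^{|D|}(1-a)^{v+S-o-2sn_1}\;\bbP(E_1\cap E_2\cap E_3\cap E_4),
\end{equation}
for any events $E_1,\dots,E_4$ which these configurations all satisfy. We now
choose the four events.

\paragraph{Step 3: ends of runs.}
Let $E_1$ be the event that the chain is in state $0$ at the upper end of every
extended run which has one. The corresponding piece either starts from $\pi$,
or is a whole extended run and has at least $k$ sites. By
Lemma~\ref{lem:1d}(a),
\[
\bbP(E_1)\le e^{-Gn_1/2}.
\]

\paragraph{Step 4: crossings.}
Let $E_2$ be the event that no two traversed fibres cross. In a cell of type
(I), call \emph{square} a plane spanned by the directions labelled $2$ and $3$.
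Suppose that a square contains $j$ and $j'$ fibres of long runs in these two
directions. Then $j,j'\le\eps s$, and each fibre of the first kind crosses each
fibre of the second kind. The sum of $jj'$ over all squares is $o'$.

Sort the squares by their orientation, and by the two in-plane coordinates of
their cell modulo $\lceil k/s\rceil+2$. There are at most $12k^2/s^2$ classes,
so one class has $\sum jj'\ge o's^2/(12k^2)$. On any piece, the fibres of this
class are separated by at least $k+s$ sites. Those which take part in a
crossing lie in bad boxes. They therefore come at least $s$ sites after a start
from $0$, or at least $L$ sites after a start from $\pi$. By
Lemma~\ref{lem:1d}(b), their traversal indicators dominate independent
Bernoulli variables of parameter $as/2$.

Put $x=asj/2$ and $y=asj'/2$, and suppose that $x\le y$. Note that
$y\le\beta/2$. The square contributes to $\bbP(E_2)$ a factor at most
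\[
1-(1-e^{-x})(1-e^{-y})\le e^{-xy/(3\beta)}=e^{-ajj'/(12\eps)}.
\]
Indeed, if $x\ge2$, the left side is at most $2e^{-x}\le e^{-x/2}$. If $x\le2$,
use $1-e^{-x}\ge x/3$ and $1-e^{-y}\ge y/\beta$. By the choice of $\eps$,
\[
\bbP(E_2)\le\exp\Bigl(-\frac{a\,o's^2}{144\,\eps k^2}\Bigr)
=e^{-9ao'/\vartheta}.
\]

\paragraph{Step 5: missing seals.}
Call a box of $D$ \emph{calm} if, within distance $2$ of it, all cells have
cost $0$ and no site is doubly covered. Let $n_3$ be the number of calm boxes.
On a calm box and its neighbours, $\cU$ is a line partition, and all rods lie
along it. The box is irregular, so one of these lines is unsealed in one of
these $27$ boxes, which then belongs to $D$. Let $E_3$ be the event that this
happens for every calm box. At least $n_3/27$ calm boxes have disjoint
neighbourhoods. By \eqref{eq:seal} and the Markov property,
\[
\bbP(E_3)\le(27L^2\delta)^{n_3/27}.
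\]

We next count the other boxes of $D$. Call a cell \emph{charged} if its cost is
at least $1/8$. By Lemma~\ref{lem:scheme}(b), if a cell has positive cost, then
it or one of its three predecessors is charged. Suppose that $b\in D$ is not
calm and that no charged cell lies within distance $4$ of $b$. Then all costs
vanish within distance $3$, and some cell within distance $2$ is of type (I)
with $A_2,A_3\ne\emptyset$.

Among the admissible schemes with $v=0$, such a scheme is determined by its set
$U_1$, in which both factors are proper and nonempty. So the scheme repeats
from cell to cell in the direction labelled $1$. Within distance $3$ of $b$ we
then find at least $L$ sites lying in two long runs. We conclude that
\begin{equation}\label{eq:sizeD}
|D|\le n_3+C\,\mathrm{cost}(\cU)+Co'/L .
\end{equation}

\paragraph{Step 6: the prescribed rods.}
For the first bound of the proposition, let $E_4$ be the sure event and $N=0$.
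For the second, let $\ell\in\sigma$ be a line crossed by $R$ or $R'$.

If $\ell$ is not a single run, its lowest run has an upper end. The piece
containing that end starts from $\pi$, and must finish in state $0$. If $\ell$
is a single run, the site where it is crossed lies in a bad box, hence in a
piece started from $\pi$. The chain must be in state $0$ on entering that site.
In both cases we require a stationary chain to be at $0$ on a specified bond.
Let $E_4$ be the intersection of these $N$ independent events. Then
$\bbP(E_4)=m^{-N}$.

\paragraph{Step 7: summation.}
In \eqref{eq:chains} we use
\[
\bbP(E_1\cap E_2\cap E_3\cap E_4)\le
\bigl(\bbP(E_1)\bbP(E_2)\bbP(E_3)\bigr)^{\vartheta/3}\,\bbP(E_4)^{1-\vartheta}.
\]
By \eqref{eq:count}, the power of $1-a$ in \eqref{eq:chains} is at most
$\exp(-av-asn_2/2+2ao'+4asn_1)$. By \eqref{eq:param}, we have
$\vartheta G/6\ge8as$ and $(27L^2\delta)^{\vartheta/81}\le e^{-\beta}$. Hence
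\eqref{eq:chains} is at most
\[
2^{|D|}\exp\bigl(-av-as(n_1+n_2)/2-ao'-\beta n_3\bigr)\,m^{-(1-\vartheta)N}.
\]
Now use \eqref{eq:count} and \eqref{eq:sizeD}, together with $\eps\le1/4$ and
$aL\ge\beta$. They bound the exponent by
$-\beta\,\mathrm{cost}(\cU)/2-c\beta|D|$. Summing over $\cU$ with
\eqref{eq:entropy} completes the proof.\hfill$\Box$

\section{Perturbation theory}\label{sec:pert}

\subsection{Skeletons}
Let $r=10k$. Split $\mathcal D$ into \emph{$r$-components}, by joining boxes at
distance at most $r$. Such a component is \emph{small} if it has at most $k$
boxes, and \emph{large} otherwise. There are at most $k^{4n}$ $r$-connected
sets of $n$ boxes containing a given box.

Project a small component $\Delta$ on the three axes, and split each projection
into maximal intervals. The products of three such intervals which meet
$\Delta$ are the \emph{rectangles} of $\Delta$. They are disjoint, cover
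$\Delta$, and have sides at most $k$. The \emph{shell} of a rectangle $K$ is
the layer of boxes surrounding it. It consists of regular boxes and meets no
other rectangle. We write $K^+$ for the union of $K$ and its shell.

\begin{lem}\label{lem:extend}
The patterns of the shell extend uniquely to a line partition of $K^+$.
\end{lem}

\begin{proof}
For a site $x$ of the shell, let $u_i(x)=1$ if the pattern line through $x$ has
direction $i$, and $u_i(x)=0$ otherwise. Write $\nabla_i$ for the discrete
derivative in direction $i$. In the shell we have $u_1+u_2+u_3=1$ and
$\nabla_iu_i=0$. Hence $\nabla_2\nabla_3u_1=0$ on every plaquette of the shell
spanned by $e_2,e_3$.

Let $J(x_2,x_3)$ be the difference between the values of $u_1$ at the two ends
of the corresponding line of $K^+$. Then $\nabla_2\nabla_3J=0$, and $J$
vanishes on the lines which miss $K$. So $J\equiv0$, and $u_1$ has a unique
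extension to $K^+$ which is constant in direction $1$. Extend $u_2$ and $u_3$
in the same way. The function $u_1+u_2+u_3-1$ is annihilated by
$\nabla_1\nabla_2\nabla_3$ and vanishes on the shell. It therefore vanishes on
$K^+$.
\end{proof}

The \emph{skeleton} $\xi$ of a configuration assigns a value to each box, as
follows. On the union $D_*$ of the large components, the value is a symbol $*$.
In the rectangles of the small components, it is the pattern given by
Lemma~\ref{lem:extend}. Elsewhere it is the actual pattern. Any two patterns of
$\xi$ on boxes with a common face match.

A \emph{polymer} is an $r$-connected set $\Delta$ of at most $k$ boxes. Two
polymers are compatible if their distance exceeds $r$. Let $X(\Delta)$ be the
set of boxes within distance $r$ of $\Delta$. Put $w(\Delta;\xi)=0$ if
$X(\Delta)$ meets $D_*$. Otherwise put
\[
w(\Delta;\xi)=\prod_{K\text{ rectangle of }\Delta}
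\cW_{K,\sigma_K}(\mathcal D=\Delta\cap K),
\]
where $\sigma_K$ is a line partition of $\bbZ^3$ which agrees with $\xi$ on
$K^+$. This weight depends only on the restriction of $\xi$ to $X(\Delta)$.

By the factorization of Section~\ref{sec:boxes}, the total weight of the
configurations with skeleton $\xi$ is
\begin{equation}\label{eq:skel}
\Theta(\xi)\sum_{\{\Delta_j\}\text{ compatible}}\ \prod_jw(\Delta_j;\xi).
\end{equation}
Here $\Theta(\xi)$ is the weight of those with no small component. It is a
product over the components of $D_*$. By Proposition~\ref{prop:cost}, for a
fixed boundary condition and any $D$,
\begin{equation}\label{eq:Theta}
\sum_{\xi:\,D_*=D}\Theta(\xi)\le\eta^{|D|}.
\end{equation}

\subsection{Cluster expansion}
We use the following form of the cluster expansion~\cite{KP86,Ue04}. A
\emph{cluster} $\cC$ is a finite multiset of polymers whose incompatibility
graph is connected. We write $\varphi^{\rm T}(\cC)$ for its Ursell coefficient,
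$\|\cC\|=\sum_{\Delta\in\cC}|\Delta|$ for its size, and $\not\sim$ for
incompatibility. Suppose that weights $u\ge0$ satisfy
\[
\sum_{\Delta'\not\sim\Delta}u(\Delta')e^{2|\Delta'|}\le|\Delta|
\qquad\text{for all }\Delta .
\]
Then, for all weights $|w|\le u$, the logarithm of the partition function of
any finite family of polymers is
$\sum_\cC\varphi^{\rm T}(\cC)\prod_{\Delta\in\cC}w(\Delta)$. Moreover
\[
\sum_{\cC\not\sim\Delta}|\varphi^{\rm T}(\cC)|\,e^{\|\cC\|}
\prod_{\Delta'\in\cC}u(\Delta')\le|\Delta| .
\]

Let $\bar w(\Delta)=\sup_\xi w(\Delta;\xi)$. A configuration in a rectangle of
$\Delta$ contains a rod misaligned with $\xi$, or else an unsealed line of
$\xi$. In the first case we sum over the position of that rod and apply
Proposition~\ref{prop:cost}. The second case has weight at most $\poly\delta$,
by \eqref{eq:seal}. So
$\bar w(\Delta)\le\poly(\zeta^{1-\vartheta}\eta^{|\Delta|}+\delta)$. Since
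$\delta k^{Ck}\le\zeta^2$, we get for every box $b$
\begin{equation}\label{eq:polysum}
\sum_{\Delta\ni b}\bar w(\Delta)e^{2|\Delta|}\le\zeta^{0.9}.
\end{equation}
The criterion therefore holds with $u=\zeta^{-3/4}\bar w$. Write
\[
\Phi(\cC;\xi)=\varphi^{\rm T}(\cC)\prod_{\Delta\in\cC}w(\Delta;\xi),\qquad
\bar\Phi(\cC)=|\varphi^{\rm T}(\cC)|\prod_{\Delta\in\cC}\bar w(\Delta),\qquad
X(\cC)=\bigcup_{\Delta\in\cC}X(\Delta).
\]
We have $b\in X(\cC)$ exactly when $\cC$ is incompatible with $\{b\}$. So, if
$n(\cC)$ is the number of polymers in $\cC$,
\begin{equation}\label{eq:KP}
\sum_{\cC:\,b\in X(\cC)}\bar\Phi(\cC)\,e^{\|\cC\|}\,\zeta^{-3n(\cC)/4}\le1 .
\end{equation}

Let $M=k^k$. A cluster is \emph{short} if $X(\cC)$ has diameter at most $M$,
and \emph{long} otherwise. We distribute the contributions of the short
clusters among the boxes, in two stages.

First, each configuration counted in $w(\Delta;\xi)$ has a set $F$ of rods
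misaligned with $\xi$. If $F\ne\emptyset$, share the weight of the
configuration equally among the rods of $F$. Let $W(R;\xi)$ be the total
received by the rod $R$ from all polymers. It depends only on $\xi$ within
distance $k^3$ of the box where $R$ starts, and it is at most
$\poly\zeta^{0.9}$.

Second, let $\Phi'(\cC;\xi)$ be what is left of $\Phi(\cC;\xi)$. Thus
$\Phi'=\Phi$ if $n(\cC)\ge2$, and $\Phi'$ is the part with $F=\emptyset$ if
$n(\cC)=1$. By \eqref{eq:KP} and the bound on unsealed lines,
\begin{equation}\label{eq:rest}
\sum_{\cC:\,b\in X(\cC)}\sup_\xi|\Phi'(\cC;\xi)|\le2\zeta^{3/2}.
\end{equation}
We define
\[
\phi(b;\xi)=\sum_{R\text{ starting in }b}W(R;\xi)
+\sum_{\cC\text{ short}:\ b\in X(\cC)}\frac{\Phi'(\cC;\xi)}{|X(\cC)|}.
\]
This depends only on $\xi$ within distance $M$ of $b$. By symmetry,
$\phi_0=\phi(b;\sigma_i)$ depends neither on $b$ nor on $i$.

\subsection{Selection of the pure partitions}
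A misaligned rod is \emph{mixed} if the $k$ lines which it crosses are not all
parallel.

\begin{lem}\label{lem:rod}
There is a number $W_0$ such that, for every line partition $\sigma$ of
$\bbZ^3$ and every misaligned rod $R$,
\[
W(R;\sigma)\le W_0-\zeta k^{-6}\,\mathbf 1_{\{R\text{ is mixed}\}}+\poly\zeta\eta .
\]
If $\sigma$ is pure, then also $W(R;\sigma)\ge W_0-\poly\zeta\eta$.
\end{lem}

\begin{proof}
By symmetry, let $R$ have direction $3$, and let at least half of the lines it
crosses have direction $1$. Let $\Omega$ be the cube of boxes of radius $k^3$
around $R$. Then $W(R;\sigma)$ is the integral of $1/|F|$ with respect to
$\cW_{\Omega,\sigma}$, over the event that $R\in F$ and that $\mathcal D$ is a
single small component. The normalizing factor of $\cW_{\Omega,\sigma}$ is at
most $1+\poly\delta$.

\smallskip
\emph{Rods which are not close to $R$.} Put $h=\lceil3\vartheta k\rceil$. Call a
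misaligned rod \emph{close} if it crosses at least $k-h$ of the lines crossed
by $R$. If $F$ contains a rod which is not close, then this rod and $R$ cross
at least $(1+3\vartheta)k$ lines. By Proposition~\ref{prop:cost}, all such
configurations contribute at most
$\poly\zeta^{1+\vartheta}\le\poly\zeta\eta$.

A rod perpendicular to $R$ shares at most one line with it. The lines shared by
two parallel rods all have the same direction, and $k-h>k/2$. So the close rods
are translates $R+ne_1+je_3$ with $|j|\le h$. Two disjoint close rods have
different values of $n$.

\smallskip
\emph{Wide families.} Let $F\ni R$ consist of close rods. Order them along
$e_1$, and let $n_1,n_2,\ldots\ge0$ be the gaps between consecutive ones. The
\emph{width} of $F$ is $\sum_j(n_j+1)$. At least $k/2-2h\ge k/3$ lines of
direction $1$ cross all the rods of $F$. So \eqref{eq:wF} gives
\[
w(F;\sigma)\le a^{|F|}\,\zeta\prod_jg_{n_j}^{k/3}.
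\]
Put $n_0=(k-1)/m$ and $t=G/12$. By Lemma~\ref{lem:1d}(a), the summand below is
at most $e^{1/12}e^{-kan/4}$ for $n<k$, and at most $e^{-kG/12}$ for $n\ge k$.
Therefore
\[
(2h+1)\,a\sum_{0\le n\le\poly}g_n^{k/3}\,e^{t\min(n+1,n_0)}
\le18\,\vartheta ka\Bigl(1+\frac4{ka}\Bigr)\le\frac12 .
\]
If the width exceeds $n_0$, then $\sum_j\min(n_j+1,n_0)\ge n_0$. We add the rods
one at a time on each side of $R$. The families of width greater than $n_0$
then contribute at most
$C\zeta e^{-tn_0}\le C\zeta e^{-\lambda/(24m^2)}\le C\zeta\eta$, and the sum
over all widths is at most $C\zeta$.

\smallskip
\emph{Narrow families.} Let $\cF$ be the collection of families $F\ni R$ of
disjoint translates $R+ne_1+je_3$, with $|j|\le h$, of width at most $n_0$. Put
\[
W_0=\sum_{F\in\cF}\frac{w(F;\sigma_1)}{|F|}.
\]
We have shown that
$W(R;\sigma)\le\sum_{F\in\cF}w(F;\sigma)/|F|+\poly\zeta\eta$.

We compare $w(F;\sigma)$ with $w(F;\sigma_1)$ row by row. The plane containing
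$F$ contains a line of $\sigma$ of direction $1$, hence none of direction $3$.
Consider a row of direction $1$ of this plane, in which $F$ covers $j\ge1$
sites. If the row belongs to $\sigma$, it contributes the same factor to both
weights. If not, its $j$ sites lie on $j$ distinct lines of direction $2$,
which contribute $m^{-j}$ to $w(F;\sigma)$. In $w(F;\sigma_1)$ the row
contributes $m^{-1}$ times $j-1$ factors $g_n$ with $n\le n_0$, and for these
\[
g_n=(1-a)^n\ge1-an_0=1/m .
\]
So $w(F;\sigma)\le w(F;\sigma_1)$ for every $F\in\cF$.

If $R$ is mixed, take $F=\{R,R+e_1\}$. Then $w(F;\sigma_1)=a^2\zeta$, while
$w(F;\sigma)\le a^2\zeta/m$. This term loses at least
$a^2\zeta G/2\ge\zeta k^{-6}$, which proves the upper bound.

\smallskip
\emph{Lower bound.} Let $\sigma=\sigma_1$ and $F\in\cF$. Suppose that every
line of $\sigma$ is sealed in every box not meeting $F$. Then $\mathcal D$ is a
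single small component. By \eqref{eq:seal}, the other configurations with
misaligned set $F$ have weight at most $\poly\delta a^{|F|}$. Finally,
$\sum_{F\in\cF}a^{|F|}\le(1+(2h+1)a)^{2k}\le e^k$, and $\delta e^k\le\zeta\eta$.
\end{proof}

Let $\cN=\cN(\xi)$ be the set of boxes $b$ such that $\xi$ does not coincide
with any $\sigma_i$ on the union of $b$ and its neighbours.

\begin{lem}\label{lem:select}
Put $\kappa=\zeta k^{-7}$. If $\cN$ is finite, then
\[
\sum_b\bigl(\phi(b;\xi)-\phi_0\bigr)\le|D_*|-\kappa|\cN| .
\]
\end{lem}

\begin{proof}
Compare $\phi(b;\xi)$ with $\phi(b;\sigma_i)$, where $\sigma_i$ is the value of
$\xi$ near $b$ if $b\notin\cN$, and is arbitrary otherwise. Each set $X(\cC)$
is connected, so the terms $\Phi'$ cancel unless $X(\cC)$ meets $\cN$. By
\eqref{eq:rest}, they contribute at most $4\zeta^{3/2}|\cN|$ in total.

The terms $W$ cancel for boxes at distance more than $k^3$ from $\cN$. The
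boxes within distance $k^3$ of $D_*$ contribute at most
$\poly\zeta^{0.9}|D_*|$. There are at most $\poly|\cN|$ other boxes, and around
each of them $\xi$ is a line partition. Whatever this partition is, exactly
$2L^3$ misaligned rods start in the box. Lemma~\ref{lem:rod} bounds the total
contribution of these boxes by $\poly\zeta\eta|\cN|$, minus $\zeta k^{-6}$ times
the number of mixed rods starting in them.

Take a box of $\cN$ at distance more than $2k^3$ from $D_*$. By
Lemma~\ref{lem:layer}, its neighbourhood contains two adjacent layers with
different directions, and hence a mixed rod. Each rod is found in this way at
most $27$ times. So there are at least $(|\cN|-\poly|D_*|)/27$ mixed rods. The
lemma follows, since $\eta$ and $\zeta^{1/2}$ absorb the factors $\poly$.
\end{proof}

\subsection{Contours}
Group the boxes into \emph{blocks} of $M^3$ boxes. We use for blocks the same
conventions as for boxes. Let $\Lambda$ be a cube of blocks. We define the
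probability measure $\mu^i_\Lambda$ by normalizing the restriction of
$\cW_{\Lambda,\sigma_i}$ to the configurations with two properties:
\begin{itemize}
\item every irregular box is at distance more than $r$ boxes from $\Lambda^c$;
\item the skeleton equals $\sigma_i$ on the outermost layer of blocks of
$\Lambda$.
\end{itemize}
These conditions involve only the two outer layers of blocks. Inside them, the
law of the rods therefore has the conditional distributions of a Gibbs state.

For a long cluster, write
\[
e^{\Phi(\cC;\xi)}=e^{-\bar\Phi(\cC)}\bigl(1+f(\cC;\xi)\bigr),\qquad
0\le f(\cC;\xi)\le4\bar\Phi(\cC).
\]
Given $\xi$, declare each long cluster with $X(\cC)\subset\Lambda$ to be
\emph{active} with probability $f/(1+f)$, independently of everything else. A
short cluster which sticks out of $\Lambda$ sees only $\sigma_i$. So, by
\eqref{eq:skel}, the joint law of the skeleton and the active clusters is
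proportional to
\begin{equation}\label{eq:joint}
\Theta(\xi)\,\exp\Bigl(\sum_b\bigl(\phi(b;\xi)-\phi_0\bigr)\Bigr)
\prod_{\cC\text{ active}}f(\cC;\xi).
\end{equation}

A block is \emph{$j$-correct} if $\xi=\sigma_j$ on it and on its $26$
neighbours, and it meets $X(\cC)$ for no active cluster $\cC$. It is
\emph{incorrect} if it is $j$-correct for no $j$. A \emph{contour} $\gamma$ is a
connected component of the set of incorrect blocks, its \emph{support},
together with a label for each component of its complement. The label is the
index $j$ of the adjacent correct blocks. We write $|\gamma|$ for the number of
blocks in the support. The \emph{type} of $\gamma$ is its exterior label, and
$\mathrm{int}_j\gamma$ is the part of its interior labelled $j$.

In a correct block, $\phi(b;\xi)=\phi_0$. Every other factor in
\eqref{eq:joint} depends on a single contour and its neighbouring blocks. The
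law of the contours is therefore proportional to $\prod\Psi(\gamma)$, over
families with non-adjacent supports in $\Lambda$ and consistent labels. Here
$\Psi(\gamma)\ge0$ is the sum of \eqref{eq:joint} over the skeletons and active
clusters for which $\gamma$ is the only contour. These weights are invariant
under translations by blocks and under permutations of the axes.

\begin{lem}\label{lem:peierls}
Let $\tau=\frac1{60}\log(1/\eta)$. Then $\Psi(\gamma)\le e^{-\tau|\gamma|}$.
\end{lem}

\begin{proof}
Consider the $27$ blocks around a block of $\gamma$. If they contain no box of
$D_*$, then $\xi$ is a line partition on them. If this partition is not pure,
they contain at least $M^2$ boxes of $\cN$, by Lemma~\ref{lem:layer}. If it is
pure, the block meets an active cluster. Let $B(\cC)$ be the number of blocks
meeting $X(\cC)$. We get
\[
|\gamma|\le27|D_*|+27|\cN|/M^2+\sum_{\cC\text{ active}}B(\cC).
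\]
Put $\tau'=\tau+2$. We have $\kappa M^2\ge27\tau'$ and
$e^{27\tau'+1}\le\eta^{-1/2}$. Lemma~\ref{lem:select} and \eqref{eq:Theta} give
\[
e^{\tau'|\gamma|}\,\Psi(\gamma)\le\sum_{D}\eta^{|D|/2}\
\prod_{\cC}\bigl(1+4\bar\Phi(\cC)e^{\tau'B(\cC)}\bigr).
\]
Here $D$ runs over the unions of large $r$-components in the support of
$\gamma$, and $\cC$ over the long clusters there.

The sum over $D$ is at most
\[
\exp\Bigl(|\gamma|M^3\sum_{n>k}(k^4\eta^{1/2})^n\Bigr)\le e^{|\gamma|}.
\]
For a long cluster, $X(\cC)$ is connected and has between $M$ and $k^4\|\cC\|$
boxes. So $\|\cC\|\ge M/k^4$ and $B(\cC)\le Ck^4\|\cC\|/M$. In particular
$\tau'B(\cC)\le\|\cC\|/2$. By \eqref{eq:KP}, the product is at most
$\exp(4|\gamma|M^3e^{-M/(2k^4)})\le e^{|\gamma|}$.
\end{proof}

We are now in the standard setting of Pirogov--Sinai theory~\cite{Za84}; we
follow the conventions of \cite[Chapter~7]{FV17}. As in~\cite{IVZ06}, the
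symmetry between the phases moves the lattice, so we must compare partition
functions in a given region. Let $Z^j(V)$ be the contour partition function in
$V$ with exterior label $j$. For $\gamma$ of type $i$, set
\[
\widetilde\Psi(\gamma)=\Psi(\gamma)\prod_j
\frac{Z^j(\mathrm{int}_j\gamma)}{Z^i(\mathrm{int}_j\gamma)} .
\]
Then $Z^i$ is the partition function of contours of type $i$, with weights
$\widetilde\Psi$ and with non-adjacency as the only constraint. The external
contours have the same law in the two descriptions.

\begin{lem}\label{lem:PS}
We have $\widetilde\Psi(\gamma)\le e^{-(\tau-1)|\gamma|}$. Consequently, for
distinct contours $\gamma_1,\dots,\gamma_n$,
\begin{equation}\label{eq:ext}
\mu^i_\Lambda(\gamma_1,\dots,\gamma_n\text{ are external contours})
\le\prod_{l=1}^n e^{-(\tau-1)|\gamma_l|}.
\end{equation}
\end{lem}

\begin{proof}
We use induction on the volume of the interior. Given $\gamma$, set to zero the
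weights $\widetilde\Psi$ of all contours whose interior is not smaller than that
of $\gamma$. This does not change the partition functions inside $\gamma$. The
three resulting polymer models are images of each other under permutations of
the axes. By the induction hypothesis their cluster expansions converge.

So, for each component $V$ of the interior of $\gamma$,
\[
\log Z^j(V)=p|V|+O(e^{-\tau/2}|\partial V|),
\]
with the same $p$ for all $j$. The boundaries of these components have total
size at most $C|\gamma|$. The ratios in $\widetilde\Psi(\gamma)$ therefore
multiply to at most $e^{|\gamma|}$. Finally, in a polymer model with
non-negative weights, the probability that given polymers are present is at
most the product of their weights.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Two independent copies}
Given two rod configurations $\omega,\omega'$, \emph{link} two adjacent sites
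if some rod of $\omega$ or of $\omega'$ contains both. Let $\omega,\omega'$ be
independent samples of two measures $\mu,\mu'$, and suppose that both have the
Gibbs conditional distributions in a finite set $V$. Let $f$ depend on the rods
meeting a set $A$, and let $\bar A$ be the set of sites joined to $A$ by linked
paths.

On the event $\bar A\subset V$, exchange the rods of $\omega$ and $\omega'$ which
lie in $\bar A$. This is a measure-preserving involution, and it exchanges
$f(\omega)$ and $f(\omega')$. Hence
\begin{equation}\label{eq:swap}
|\mu(f)-\mu'(f)|\le2\|f\|_\infty\,\bbP(\bar A\not\subset V).
\end{equation}
If $\mu=\mu'$ and $g$ depends on the rods meeting a set disjoint from $V$, we
apply the same involution to $(f(\omega)-f(\omega'))g(\omega)$. This gives
\begin{equation}\label{eq:cov}
|\mu(fg)-\mu(f)\mu(g)|\le2\|f\|_\infty\|g\|_\infty\,\bbP(\bar A\not\subset V).
\end{equation}

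For a block $B$, let $B^{(n)}$ be the cube of blocks of radius $n$ around it.

\begin{lem}\label{lem:link}
Let $\omega$ have law $\mu^i_\Lambda$, and let $\omega'$ be an independent sample
of any translate of $\mu^i_{\Lambda'}$ by a vector of $\bbZ^3$. Suppose that
$B^{(4n)}$ lies in both volumes. Then a linked path joins $B^{(n)}$ to the
complement of $B^{(3n)}$ with probability at most $Ce^{-cn}$.
\end{lem}

\begin{proof}
Blocks refer to the grid of $\omega$. Call a block $B'$ \emph{exposed} if
$B'^{(3)}$ meets neither the support nor the interior of any contour of either
copy. Both skeletons then equal $\sigma_i$ there. Call $B'$ \emph{leaky} if it
is exposed and a linked path joins it to the complement of $B'^{(1)}$. Let $\cG$
consist of the leaky blocks, and of the blocks $B'$ such that $B'^{(3)}$ meets
the support of an external contour of either copy. We claim that, for every set
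$A$ of blocks in $B^{(3n)}$,
\begin{equation}\label{eq:G}
\bbP(A\subset\cG)\le Ce^{-c\tau|A|}.
\end{equation}

A contour $\gamma$ puts at most $8^3|\gamma|$ blocks in $\cG$. Let $N_A$ be the
number of blocks of $A$ put in $\cG$ by the external contours of one copy. By
\eqref{eq:ext}, the expectation of $e^{\tau N_A/1024}$ is at most $e^{|A|}$.
This takes care of the blocks near contours.

For the leaky blocks, condition on both skeletons and on the active clusters.
From a path which makes $B'$ leaky, extract $N=\lfloor M/(3k^4)\rfloor$ sites in
$B'^{(1)}$ by successive last exits from cubes of radius $k^4L$. Their mutual
distances are at least $k^4L$, and each site has $\poly$ possible positions
given the previous one. At each of these sites $x$, one of two things happens.

\smallskip
\emph{Case 1: one of the copies has a small component within $k^3$ boxes of
$x$.} Distinct sites involve distinct components. Given the skeleton, specified
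polymers are present with probability at most the product of their weights. By
\eqref{eq:polysum}, each site of this kind costs a factor $\poly\zeta^{0.9}$.

\smallskip
\emph{Case 2: there is no such component.} Then only $i$-rods occur near $x$,
and the path must follow the line of direction $i$ through $x$. On one side of
$x$, no nearby bond of this line has state $0$ in both copies. Test $k^2$ bonds
at spacing $3L$ on that side, conditionally on the small components. States on
faces between regular boxes are independent with law $\pi$. Given its first
state, the path inside a regular box is within $\delta$ of the chain in total
variation. So the tested states are independent, and each is $0$ with
probability at least $1/(2m)$. Each site of this kind costs a factor
$2(1-1/(4m^2))^{k^2}\le\zeta$.

\smallskip
A given exposed block is therefore leaky with conditional probability at most
\[
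(3ML)^3\bigl(\poly\zeta^{0.9}\bigr)^N\le e^{-\tau}.
\]
These bounds multiply over blocks at mutual distances at least $4$. This proves
\eqref{eq:G}.

By \eqref{eq:G}, except with probability $Ce^{-cn}$, every component of $\cG$ in
$B^{(3n)}$ has fewer than $n$ blocks. Add to $B^{(n)}$ the components which meet
or touch it, and let $\mathcal S$ be the exterior boundary of the resulting set.
Then $\mathcal S$ lies in $B^{(2n+1)}$, avoids $\cG$, and separates $B^{(n)}$
from infinity. It is connected, as is the exterior boundary of any finite
connected set~\cite{Ti13}.

So either $\mathcal S$ lies in the interior of one external contour, or all its
blocks are exposed. In the first case that contour has diameter at least $n$,
which has probability at most $Ce^{-cn}$ by \eqref{eq:ext}. In the second case
no block of $\mathcal S$ is leaky, and no linked path joins $B^{(n)}$ to the
complement of $B^{(3n)}$.
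\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
A rod intersects $d=2k^2+2k-2$ other rods. The hard-core gas on a graph of
degree $d$ has a unique Gibbs state when $z<1/(d-2)$, by~\cite{vdBS94}. This
gives the first statement.

By \eqref{eq:swap} and Lemma~\ref{lem:link}, the law of the rods under
$\mu^i_\Lambda$ converges as $\Lambda\uparrow\bbZ^3$. The limit $\mu^i$ is a
Gibbs state. It is translation invariant, because the lemma allows an arbitrary
shift of the second copy. The event in the lemma is local, so its bound also
holds for two copies of $\mu^i$. Then \eqref{eq:cov} gives the exponential decay
of correlations. This bound does not depend on the size of the support of $g$.
Hence $\mu^i$ is tail trivial, that is, extremal.

By \eqref{eq:ext}, the origin lies in the support or the interior of a contour
with probability at most $e^{-\tau/2}$. By \eqref{eq:polysum}, it lies in a
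rectangle of a small component with probability at most $\poly\zeta^{0.9}$.
Outside these events, its box is regular with pattern $\sigma_i$. The states on
its line in that box are then within $\delta$ of the stationary chain, for which
a site is covered with probability $1-(1-a)/m=\rho$. Since
$\tau=c_1\lambda/(60m^9)$, this proves the bounds on the densities. The three
states are distinct, because $\rho\ge1/k$.\hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:all}}
Let $\nu$ be a translation invariant, ergodic Gibbs state. We shall show that
$\nu=\mu^j$ for some $j$. The theorem then follows. Indeed, the average of the
translates of a periodic state is a mixture of ergodic ones, and the
decomposition of a Gibbs state into extremal states is unique.

\paragraph{Comparison with $\mu^1_\Lambda$.}
Let $V$ be $\Lambda$ with its two outer layers of blocks removed, and let $Z_V$
be the partition function of the rods contained in $V$. Fix a family of $N$
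disjoint rods in $V$, and consider the probability that these are exactly the
rods contained in $V$. Under $\nu$ it is at most $e^{K|\partial\Lambda|}z^N/Z_V$,
for some $K=K(k,z)$, by the Gibbs property. Under $\mu_\Lambda^1$ it is at least
$e^{-K|\partial\Lambda|}z^N/Z_V$, as we see by filling $\Lambda\setminus V$ with
sealed lines of direction $1$.

So an event concerning these rods has $\nu$-probability $o(1)$ whenever its
$\mu^1_\Lambda$-probability is exponentially small in $|\Lambda|$. This remains
true after taking products with other, independent, measures.

Let $\omega$ have law $\mu^1_\Lambda$, and let $\omega^j$ have law
$\mu^j_\Lambda$ for $j=1,2,3$, all independent. Fix a large $n$. Say that a
block $B$ with $B^{(4n)}\subset V$ \emph{fails} if, for each $j$, a linked path
of $(\omega,\omega^j)$ joins $B^{(n)}$ to the complement of $B^{(3n)}$.

\paragraph{Long contours are rare.}
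Call a contour \emph{long} if its diameter is at least $n$, and \emph{short}
otherwise. Multiply $\Psi(\gamma)$ by $e^{|\gamma|}$ for every long contour. The
new model has the same symmetries, so Lemma~\ref{lem:PS} applies to it with
$\tau-1$ in place of $\tau$. The weights $\widetilde\Psi$ of the short contours
are unchanged.

Comparing the two cluster expansions, we find that the total size $T$ of the
long contours of $\omega$ satisfies
$\mu^1_\Lambda(e^T)\le\exp(e^{-n}|\Lambda|)$. Hence $T\le n^{-4}|\Lambda|$,
except with probability exponentially small in $|\Lambda|$.

\paragraph{Few blocks fail.}
Condition on the long contours of $\omega$. They give a label $j(B)$ to each
block $B$ outside their supports. The short contours which lie in the interior
of no other short contour satisfy \eqref{eq:ext}, by the same polymer
representation.

Define $\cG$ as in the proof of Lemma~\ref{lem:link}, with three changes. Use
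these outermost short contours for $\omega$, and the external contours of all
three $\omega^j$. Require in addition that $B^{(3)}$ avoid the supports of the
long contours of $\omega$, for $B$ to be exposed. Test whether $B$ is leaky with
the pair $(\omega,\omega^{j(B)})$. The proof of \eqref{eq:G} is unchanged.

If $N\ge n^{-4}|\Lambda|$, then at most $C^N$ sets of $N$ blocks in $\Lambda$
are unions of connected sets of size at least $n$. So, except with probability
exponentially small in $|\Lambda|$, the components of $\cG$ of size at least $n$
cover at most $n^{-4}|\Lambda|$ blocks of $V$.

By the last part of the proof of Lemma~\ref{lem:link}, a block $B$ can fail only
for one of two reasons:
\begin{enumerate}
\item[(i)] $B^{(3n)}$ meets such a component of $\cG$, or the support of a long
contour of $\omega$;
\item[(ii)] a long external contour of some $\omega^j$ has $B$ in its support or
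its interior.
\end{enumerate}
We have shown that, except with probability exponentially small in $|\Lambda|$,
at most $C|\Lambda|/n$ blocks fail without satisfying (ii). This statement
involves $\omega$ only through its rods in $V$. It therefore holds with
probability $1-o(1)$ when $\omega$ has law $\nu$. For a given block, (ii) has
probability at most $Ce^{-cn}$, whatever the law of $\omega$.

Now average over $B$ and let $\Lambda\uparrow\bbZ^3$. By \eqref{eq:swap} and
Lemma~\ref{lem:link}, we may replace $\mu^j_\Lambda$ by $\mu^j$. We conclude
that, under $\nu\otimes\mu^1\otimes\mu^2\otimes\mu^3$, the block of the origin
fails with probability at most $C/n$.

\paragraph{Conclusion.}
Almost surely, the block of the origin does not fail for infinitely many $n$.
So, for some $j$, the pair $(\omega,\omega^j)$ has no infinite linked path with
positive probability. Since $\mu^j$ is mixing, $\nu\otimes\mu^j$ is ergodic, and
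this probability equals one. Letting $V\uparrow\bbZ^3$ in \eqref{eq:swap} gives
$\nu=\mu^j$.\hfill$\Box$

\end{document}
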